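\documentclass[11pt]{amsart}
\usepackage[a4paper,centering,left=3.2cm,right=3.2cm]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem*{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\oG}{\overline{\Gamma}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title{Sharp and singly exponential CFSG-free bounds in Jordan's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

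\begin{abstract}
We prove without CFSG that, for large $n$, every finite subgroup of $\GL_n(\CC)$ has a normal abelian subgroup of index at most $(n+1)!$, which is optimal. The same bound holds in the Larsen--Pink theorem in every characteristic $p>n^{C}$. Over an arbitrary field we obtain the bound $e^{O(n^2\log^2n)}$. The previous CFSG-free bounds were $e^{O(n^2/\log n)}$ over $\CC$, due to Blichfeldt, and $n^{n^{O(n^{10})}}$ in general, due to Bajpai and Dona.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{se:intro}

A finite group of complex matrices is never far from being abelian. The precise statement goes back to 1878~\cite{Jor78}.

\begin{theorem}[Jordan's theorem]\label{th:jordan}
There is a function $J(n)$ such that every finite subgroup of $\GL_n(\CC)$ has a normal abelian subgroup of index at most $J(n)$.
\end{theorem}

Work of Blichfeldt beginning with~\cite{Bli04} gives $J(n)=e^{O(n^2/\log n)}$; see~\cite[\S 30]{Dor71}. As M\"uller records in~\cite{Mul26}, this has remained the best bound available without the Classification of Finite Simple Groups (CFSG). Using CFSG, and following Weisfeiler~\cite{Wei84}, Collins~\cite{Col07} showed that the optimal value is $(n+1)!$ for $n\geq71$.

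In characteristic $p$ one must also allow for $p$-groups and for groups of Lie type. Our main result is the following.

\begin{theorem}\label{th:main}
There are absolute constants $C,n_0$ with the following property. Let $K$ be a field of characteristic $p\geq0$, and let $\Gamma\leq\GL_n(K)$ be finite. Then $\Gamma$ has normal subgroups $\Gamma_3\leq\Gamma_2\leq\Gamma_1$ such that
\begin{enumerate}[(a)]
\item\label{main-a} $|\Gamma/\Gamma_1|\leq e^{Cn^2\log^2n}$;
\item\label{main-b} $\Gamma_1/\Gamma_2$ is a direct product of finite simple groups of Lie type in characteristic $p$ (trivial if $p=0$);
\item\label{main-c} $\Gamma_2/\Gamma_3$ is abelian, and $p$ does not divide its order;
\item\label{main-d} $\Gamma_3$ is a $p$-group (trivial if $p=0$).
\end{enumerate}
If $n\geq n_0$, and either $p=0$, or $p\nmid|\Gamma|$, or $p>n^C$, then the subgroups can be chosen so that
\begin{equation}\label{eq:sharp}
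|\Gamma/\Gamma_1|\leq(n+1)!.
\end{equation}
\end{theorem}

The proof uses neither CFSG nor the odd order theorem. The subgroup $\mathrm{Sym}(n+1)$ of $\GL_n(K)$ shows that \eqref{eq:sharp} is optimal. For $p=0$ we recover Collins's value of $J(n)$ for all large $n$.

Larsen and Pink~\cite{LP11} gave the first CFSG-free proof that $|\Gamma/\Gamma_1|$ can be bounded in terms of $n$. Bajpai and Dona~\cite[Thm.~1.2]{BD24} made their argument quantitative and obtained $n^{n^{2^{23}n^{10}}}$, so \eqref{main-a} removes one exponential. With CFSG, the bound $(n+2)!$ is known in every characteristic for $n\geq71$~\cite{Col08}. We do not reach this when $p\leq n^C$ and $p$ divides $|\Gamma|$: in that range we prove only \eqref{main-a}. The constants $C,n_0$ are effective, but we have not computed them.

\subsection{Outline of the strategy}

Sections~\ref{se:sylow}--\ref{se:prim} concern primitive complex groups. In Section~\ref{se:sylow} we observe that spectral projections cannot have small denominators. This bounds the Sylow subgroups, and gives a first estimate $e^{O(n\log^2n)}$. In Section~\ref{se:alt} we turn that estimate into a spectral gap, and deduce that a large simple group with an element close to a scalar is alternating. In Section~\ref{se:prim} we show that, in the absence of such elements, the character is rational at almost all primes and the order is much smaller than $n!$.

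Section~\ref{se:dimest} replaces the Zariski closure by its analogue in a fixed degree. This yields a dimensional estimate that is linear in the degree of the variety. In Section~\ref{se:lie} we recognize groups of Lie type by induction on the dimension, passing to a centralizer in the spirit of Brauer and Fowler~\cite{BF55}. The theorem of Larsen and Pink is used only in bounded rank. Section~\ref{se:final} combines the two halves of the paper.

\subsection{Notation}

All implicit constants are absolute. We write $\oG$ for the image in $\PGL_n$ of $\Gamma\leq\GL_n$. A linear or projective group is \emph{primitive} if it is irreducible and does not permute the summands of any nontrivial direct sum decomposition. The \emph{support} of $g\in\GL_n$, or of its image in $\PGL_n$, is $\nu(g)=\min_\lambda\rk(g-\lambda)$. It is invariant under conjugation, and $\nu(gh)\leq\nu(g)+\nu(h)$.

\section{Sylow subgroups}\label{se:sylow}

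In this section $\Gamma\leq\GL_n(\CC)$ is finite and primitive, and $p$ is any prime. After conjugating, we may assume that $\Gamma$ has algebraic entries. Let $\cO$ be the ring of all algebraic integers. Every matrix in the $\cO$-span $\cO\Gamma$ has its eigenvalues in $\cO$.

For an algebraic number $\alpha\neq0$, let $\|\alpha\|$ be the geometric mean of the absolute values of its conjugates. This function is multiplicative, and $\|\alpha\|\geq1$ for $\alpha\in\cO$. If $\zeta$ is a root of unity of order $p^j>1$, then $\|1-\zeta\|=p^{1/\varphi(p^j)}$.

\begin{lemma}\label{le:idem}
Let $A\leq\Gamma$ be abelian, and let $e\neq0,1$ be an idempotent with $\alpha e\in\cO A$ for some algebraic $\alpha\neq0$. Then $\|\alpha\|\geq\sqrt2$.
\end{lemma}

\begin{proof}
If all the $\Gamma$-conjugates of $e$ commuted, then $\Gamma$ would permute their joint eigenspaces. So $ef-fe\neq0$ for some conjugate $f$.

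With respect to a $\Gamma$-invariant Hermitian form, $e$ and $f$ are orthogonal projections. Thus $ef-fe=\frac14[2e-1,2f-1]$ is skew-Hermitian of norm at most $\frac12$, and it has an eigenvalue $\beta\neq0$. The norm bound also applies to every Galois conjugate of $(\Gamma,e,f)$, so $\|\beta\|\leq\frac12$. On the other hand $\alpha^2\beta\in\cO$, so $\|\alpha\|^2\|\beta\|\geq1$.
\end{proof}

In a large abelian group some weights can be isolated by a short product. To find it we use the matroid partition theorem~\cite{Edm65}: if $|Y|\leq\kappa\dim\langle Y\rangle$ for every subfamily $Y$ of a finite family of vectors, with $\kappa$ an integer, then the family splits into $\kappa$ independent ones.

\begin{lemma}\label{le:homoc}
Let $p\geq11$, and let $A\leq\Gamma$ be abelian with $\overline A\simeq(\mathbb Z/p^j\mathbb Z)^k$, where $j,k\geq1$. Then $k=O(n\sqrt{\log p/p^{j}})$. If $j=1$, then $k=O(n\log p/p)$.
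\end{lemma}

\begin{proof}
Dividing each $a\in A$ by the value on it of one fixed weight does not change $\cO A$. So we may assume that $A\simeq(\mathbb Z/p^j\mathbb Z)^k$, and that its set of weights $X$ contains the trivial character. For $Y\subseteq X$, let $r(Y)$ be the $\FF_p$-rank of the restrictions of $Y$ to $\{a\in A:a^p=1\}$. Then $r(X)=k$ and $|X|\leq n$. If $r(Y)=|Y|$, then $Y$ is part of a basis of the dual group of $A$.

Let $\kappa=\lfloor n/k\rfloor+1\leq2n/k$, and choose $F\subseteq X$ minimizing $\kappa r(F)-|F|$. Comparison with the empty set shows that $F\neq X$. By minimality,
\begin{equation}\label{eq:matroid}
|Y|\leq\kappa r'(Y)\quad\text{for all }Y\subseteq X\setminus F,\qquad\text{where }r'(Y)=r(Y\cup F)-r(F).
\end{equation}
In particular the trivial character lies in $F$. Fix $\lambda\in X\setminus F$, and let $X_1$ be the set of $\mu\in X\setminus F$ with $r'(\{\lambda,\mu\})=1$. Then $|X_1|\leq\kappa$.

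By \eqref{eq:matroid}, every $Y\subseteq X\setminus(F\cup X_1)$ satisfies $|Y|\leq2\kappa(r'(Y\cup\{\lambda\})-1)$. So we can partition $X\setminus(F\cup X_1)$ into sets $Y_1,\ldots,Y_{2\kappa}$ with $r'(Y_i\cup\{\lambda\})=|Y_i|+1$. Put $Y_0=\emptyset$, and fix a maximal independent subset $F_0$ of $F$. For $0\leq i\leq2\kappa$, choose $a_i\in A$ in the kernel of all characters in $F_0\cup Y_i$ and with $\lambda(a_i)$ of order $p^j$. Define
\begin{gather*}
b=a_0^{p^{j-1}},\qquad X_0=\{\mu\in X_1:\mu(b)=\lambda(b)\},\\
\Phi=\prod_{i=1}^{2\kappa}(a_i-1)\prod_{\mu\in X_1\setminus X_0}(a_0-\mu(a_0)).
\end{gather*}
View the elements of $\cO A$ as functions on $X$. Then $b-1$ vanishes on $F$, and $\Phi$ vanishes outside $F\cup X_0$. At a point of $X_0$, each factor of $\Phi$ is a difference of two roots of unity whose ratio has order $p^j$. So the distinct values $\beta_1,\ldots,\beta_s$ of $\Phi$ on $X_0$ are nonzero and satisfy $\|\beta_i\|\leq p^{3\kappa/\varphi(p^j)}$.

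We have $s\leq\kappa$. If $j=1$ then $s=1$, because the members of $X_0$ agree modulo $\langle F_0\rangle$. The element
\[
(b-1)\Big(\prod_i\beta_i-\prod_i(\beta_i-\Phi)\Big)\in\cO A
\]
is $(\lambda(b)-1)\prod_i\beta_i$ times the indicator function of $X_0$. Lemma~\ref{le:idem} gives
\[
\frac{\log2}{2}\leq\frac{\log p}{p-1}+\frac{3\kappa s\log p}{\varphi(p^j)}.
\]
Since $p\geq11$, we get $\kappa s\geq\varphi(p^j)/(30\log p)$, and both claims follow.
\end{proof}

\begin{theorem}\label{th:crude}
Let $\Gamma\leq\GL_n(\CC)$ be finite and primitive. Then the $p$-part of $|\oG|$ satisfies $\log|\oG|_p=O(n\log^2p/p)$ for every prime $p$, and $\log|\oG|=O(n\log^2n)$.
\end{theorem}

\begin{proof}
A Sylow $p$-subgroup of $\Gamma$ is monomial, so it has an abelian subgroup $A$ of index at most $(n!)_p\leq p^{n/(p-1)}$. For $p\leq7$ we use Blichfeldt's bound $|\overline A|\leq6^{n-1}$, valid for any abelian subgroup of a primitive group~\cite[\S 30]{Dor71}.

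For $p\geq11$, let $k_j$ be the number of cyclic factors of $\overline A$ of order at least $p^j$. By Lemma~\ref{le:homoc}, $\log|\overline A|=\log p\sum_jk_j=O(n\log^2p/p)$. This proves the first claim. It follows that only primes $p\leq n^{O(1)}$ divide $|\oG|$, and summing over them gives the second.
\end{proof}

\section{Finding an alternating group}\label{se:alt}

This section is devoted to the following result. With CFSG, a statement of this kind follows from Gluck's bounds on character ratios~\cite{Glu95}.

\begin{theorem}\label{th:alt}
Let $S\leq\mathrm{PU}_n(\CC)$ be an irreducible non-abelian finite simple group, of order larger than a suitable absolute constant. If $|\tr g|\geq\frac{15}{16}n$ for some $g\in S\setminus\{1\}$, then $S$ is an alternating group.
\end{theorem}

Let $d$ be the least degree of a nontrivial linear representation $V_0$ of $S$. This representation is primitive, since an action on at most $d$ blocks would give a smaller one. By Theorem~\ref{th:crude},
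\[
R:=\log_2|S|=O(d\log^2d),
\]
and in particular $d$ is large. We write $a\lesssim b$ for $a\leq(\log d)^{O(1)}b$, so that $R\lesssim d$.

\subsection{Large classes}

We start from the commutator inequality in Frobenius's proof of Theorem~\ref{th:jordan}.

\begin{lemma}\label{le:class}
There is a conjugacy class $\cC\neq\{1\}$ of $S$ such that two random elements of $\cC$ fail to commute with probability $\varepsilon\leq2^{10}/d$.
\end{lemma}

\begin{proof}
Let $\cC\neq\{1\}$ minimize $\ell=n-|\tr g|$, so that $0<\ell\leq n/16$. Represent each $g\in\cC$ by the unitary matrix of trace $n-\ell$. Put $A_g=(g-1)^*(g-1)$ and $B_g=A_g-2\ell/n$. Then $0\leq A_g\leq4$ and $\tr A_g=2\ell$, so $\|B_g\|_2^2\leq8\ell$ in the Hilbert--Schmidt norm. If $g,h\in\cC$ do not commute in $S$, the minimality of $\ell$ gives
\[
2\ell\leq\|ghg^{-1}h^{-1}-1\|_2^2=\|(g-1)(h-1)-(h-1)(g-1)\|_2^2\leq4\tr(A_gA_h).
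\]
Hence $\tr(B_gB_h)\geq\ell/2-4\ell^2/n\geq\ell/4$.

The positive operator $B\mapsto\mathbb E_h\tr(BB_h)B_h$ on traceless matrices commutes with $S$ and has trace at most $8\ell$. Its eigenspaces have dimension at least $d$, since $S$ fixes no nonzero traceless matrix. So its norm is at most $8\ell/d$, and
\[
\varepsilon\ell^2/16\leq\mathbb E_h\tr(B_gB_h)^2\leq64\ell^2/d.\qedhere
\]
\end{proof}

Let $\mu$ be the uniform probability measure on $\cC$. Call $X\subseteq\cC$ a \emph{large class} if $\mu(X)>\frac12$ and $X$ is a conjugacy class of $\langle X\rangle$. For example, $\cC$ is one. Let $\pi_g\in\CC S$ be the average of the elements of $\langle g\rangle$, and put
\[
\Delta_X=1-\mathbb E_{g\in X}\pi_g.
\]
On a nontrivial irreducible representation $U$ of $\langle X\rangle$, this central element acts as the scalar $\operatorname{codim}U^g/\dim U$, where $g\in X$. The scalar is at least $1/R$, because $\langle X\rangle$ is generated by at most $R$ elements of $X$. So, in every unitary representation $U$ of $S$,
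\begin{equation}\label{eq:gap}
\Delta_X\geq1/R\quad\text{on the orthogonal complement of the fixed space }U^X.
\end{equation}

\begin{lemma}\label{le:giant}
Let $H\leq S$ satisfy $\mu(\cC\setminus H)\lesssim1/d$. Then some conjugacy class $X(H)$ of $H$ is a large class, and $1-\mu(X(H))\lesssim1/d$.
\end{lemma}

\begin{proof}
Let $Y$ run over the orbits of $H$ on $\cC$. In $L^2(\mu)$, the sum $\sum_Y\langle(1-\pi_g)1_Y,1_Y\rangle$ vanishes for $g\in H$ and is at most $\varepsilon$ for all $g\in\cC$. Applying \eqref{eq:gap} to $\cC$, we get
\[
1-\sum_Y\mu(Y)^2\leq R\varepsilon\mu(\cC\setminus H)\lesssim1/d.
\]
So some orbit $X$ has $1-\mu(X)\lesssim1/d$. It meets $H$, so it lies in $H$. By the same argument, $\langle X\rangle$ has an orbit of measure greater than $\frac12$. Since $\langle X\rangle\unlhd H$, its orbits on $X$ have equal size, so there is only one.
\end{proof}

The next proof follows Karger's method for counting minimum cuts~\cite{Kar93}.

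\begin{lemma}\label{le:count}
Let $X$ be a large class with $1-\mu(X)\lesssim1/d$, and let $U$ be a unitary representation of $S$ with $\log\dim U\lesssim1$. Then the number $M$ of $S$-translates of $U^X$ satisfies $\log M\lesssim1$.
\end{lemma}

\begin{proof}
Let $W\perp U^X$ be a subspace, with orthogonal projection $P_W$. Then
\[
\dim W-\dim(W\cap U^g)=\rk((1-\pi_g)P_W)\geq\tr((1-\pi_g)P_W).
\]
By \eqref{eq:gap}, the right-hand side has mean at least $\dim W/R$ over $g\in X$. Hence, for $k=\lceil R\log(2\dim U)\rceil$, the common fixed space of $k$ random elements of $X$ is $U^X$ with probability at least $\frac12$. If we draw the elements from $\cC$ instead, each translate of $U^X$ arises with probability at least $\frac12\mu(X)^k$. So $M\leq2\mu(X)^{-k}$.
\end{proof}

\subsection{A doubly transitive action}

In $\mathrm{Alt}(m)$, the $3$-cycles fixing a given point form a large class. We recover the points in the same way.

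\begin{lemma}\label{le:omega}
There is an $S$-orbit $\Omega$ of large classes $X\neq\cC$ such that $1-\mu(X)\lesssim1/d$, $\log|\Omega|\lesssim1$, and $\langle X,Y\rangle=S$ for all distinct $X,Y\in\Omega$.
\end{lemma}

\begin{proof}
Fix $g_0\in\cC$. Let $X_0=X(C_S(g_0))\neq\cC$, and let $\Omega_0$ be its $S$-orbit. The pointwise stabilizer $H_0$ of $\mathrm{End}(V_0)^{X_0}$ lies between $\langle X_0\rangle$ and $C_S(g_0)$, so $X(H_0)=X_0$. Thus this fixed space determines $X_0$, and Lemma~\ref{le:count} gives $\log|\Omega_0|\lesssim1$.

Let $X$ be a maximal large class with $X_0\subseteq X\neq\cC$, and let $\Omega$ be its orbit. If $Y\in\Omega\setminus\{X\}$, then $X\cap Y\neq\emptyset$, so $X\cup Y$ lies in one conjugacy class of $\langle X,Y\rangle$. This is a large class, so it equals $\cC$, and $\langle X,Y\rangle=S$.

The group $\langle X\rangle$ is intransitive on $\Omega_0$, or else $X$ would contain every conjugate of $X_0$. So the pointwise stabilizer $H$ of $(\CC^{\Omega_0})^X$ is a proper subgroup, and $X(H)=X$ by maximality. A second application of Lemma~\ref{le:count} gives $\log|\Omega|\lesssim1$.
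\end{proof}

For $X\in\Omega$, let $P_X$ be the operator on $\ell^1(\Omega)$ that averages over $\langle X\rangle$.

\begin{lemma}\label{le:commute}
For all $X,Y\in\Omega$ we have $\|P_XP_Y-P_YP_X\|_{1\to1}\lesssim1/d$.
\end{lemma}

\begin{proof}
Let $\eta=1-\mu(X)$, and let $\sigma(Z)=|\cC|^{-1}\sum_{g\in Z}\pi_g$ for $Z\subseteq\cC$. Put
\[
a=\sigma(\cC\setminus(X\cup Y)),\qquad b=\sigma(Y\setminus X),\qquad c=\sigma(X\setminus Y).
\]
The element $a+b=\sigma(\cC\setminus X)$ commutes with $\langle X\rangle$, and hence with $c$. Likewise $a+c$ commutes with $b$. As $\sigma(\cC)$ is central, the additive commutators satisfy
\[
[\sigma(X),\sigma(Y)]=[a+b,a+c]=[b,a]=[c,b].
\]
The measure of $\{g\in\cC\setminus X:gh\neq hg\}$ is the same for all $h\in X$, so it is at most $2\eta\varepsilon$ by double counting. Since $\mu(X\setminus Y)\leq\eta$, we get $\|[c,b]\|_1\leq4\eta^2\varepsilon$ in $\ell^1(S)$. Therefore $\|[\Delta_X,\Delta_Y]\|_1\lesssim d^{-3}$.

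For $t\geq0$, both $e^{-t\Delta_X}$ and $e^{-t\Delta_Y}$ are probability measures. Using the identity $[e^{-tA},B]=-\int_0^te^{-sA}[A,B]e^{-(t-s)A}\,ds$ twice, we obtain
\[
\|[e^{-t\Delta_X},e^{-t\Delta_Y}]\|_1\lesssim t^2d^{-3}.
\]
By \eqref{eq:gap}, $\|e^{-t\Delta_X}-P_X\|_{1\to1}\leq|\Omega|e^{-t/R}$ on $\ell^1(\Omega)$, and similarly for $Y$. Now take $t=R\log(d|\Omega|)\lesssim d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:alt}]
Fix distinct $X,Y\in\Omega$, and let $\theta<\frac14$ be the norm in Lemma~\ref{le:commute}. For $z\in\Omega$, the probability measure $\omega_z=P_XP_Y\delta_z$ has support $\langle X\rangle\langle Y\rangle z$. It depends only on the $\langle Y\rangle$-orbit of $z$. It is also within $\theta$ of $P_YP_X\delta_z$, which depends only on the $\langle X\rangle$-orbit of $z$. Hence $\|\omega_w-\omega_z\|_1\leq2\theta$ for all $w$ in the support of $\omega_z$.

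So any two of the measures $\omega_z$ are either within $4\theta$ of each other, or have disjoint supports and distance $2$. As $8\theta<2$, the first alternative is an equivalence relation on $\Omega$. Each equivalence class is invariant under $\langle X,Y\rangle=S$, so there is only one.

The mean of the $\omega_z$ is the uniform measure on $\Omega$, which is therefore within $4\theta<1$ of $\omega_Y$. But $\omega_Y$ is uniform on the $\langle X\rangle$-orbit of $Y$, so this orbit contains more than half of $\Omega$. This holds for every $Y\neq X$, and $\langle X\rangle$ fixes $X$. Thus $S$ is $2$-transitive on $\Omega$.

An element $g\in\cC$ fixes every $X$ that contains it, so it moves a proportion $\lesssim1/d$ of $\Omega$. By Bochert's theorem~\cite[Thm.~5.4A]{DM96}, a $2$-transitive group with a nontrivial element moving less than $\frac18$ of the points contains the alternating group. So $S=\mathrm{Alt}(\Omega)$.
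\end{proof}

\section{Primitive complex groups}\label{se:prim}

We now treat groups with no element of small support. The use of Galois conjugate characters to find an element whose order has many prime factors goes back to Blichfeldt.

\begin{proposition}\label{pr:large}
Let $\Gamma\leq\GL_n(\CC)$ be finite and primitive, with $\nu(g)>n/64$ for all non-scalar $g\in\Gamma$. Then $\log|\oG|\leq\left(\frac{127}{128}+o(1)\right)n\log n$.
\end{proposition}

\begin{proof}
We may assume that $\Gamma\leq\SL_n(\CC)$. For $p\nmid n$, no nontrivial $p$-element is scalar, and $O_p(\Gamma)=1$ by Clifford's theorem.

\emph{Element orders.} Suppose that $g\in\Gamma$ has order $\prod_{p\in\mathcal P}p$, where no $p\in\mathcal P$ divides $n$. We claim that $|\mathcal P|\leq128\log_2n$.

Let $\lambda$ be chosen uniformly among the $n$ eigenvalues of $g$, with $p$-part $\lambda_p$ and $p'$-part $\lambda_{p'}$. The chain rule for entropy (in base $2$) gives $\sum_{p}H(\lambda_p\mid\lambda_{p'})\leq\log_2n$. A distribution with largest atom $a$ has entropy at least $1-a$. So for some $p\in\mathcal P$ we can choose an eigenspace of $g_p$ inside each eigenspace of $g_{p'}$, in such a way that the sum of the chosen spaces has codimension at most $\rho:=n\log_2n/|\mathcal P|$.

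Take a $\Gamma$-invariant lattice over a sufficiently large discrete valuation ring of residue characteristic $p$. It is the direct sum of its $g_{p'}$-eigenlattices, and each chosen space cuts out a direct summand of one of them. So $g_p-1$ has rank at most $\rho$ on the reduction of the lattice.

Since $g_p\notin O_p(\Gamma)$, the Baer--Suzuki theorem provides two conjugates of $g_p$ that do not generate a $p$-group. Let $h\neq1$ be a $p'$-element of the group they generate. Then $h-1$ has rank at most $2\rho$ on the reduction, and hence also on $\CC^n$. So $2\rho>n/64$, proving the claim.

\emph{Irrational primes.} Let $\chi$ be the character of $\Gamma$ on $\CC^n$. Call a prime $p\nmid n$ \emph{irrational} if $\chi^\tau\neq\chi$ for some Galois automorphism $\tau$ fixing the roots of unity of order prime to $p$, and \emph{rational} otherwise. In the irrational case, $\chi$ and $\chi^\tau$ are orthonormal and agree on $p'$-elements. Summing over the $g$ of order divisible by $p$, we get
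\[
2|\Gamma|=\sum|\chi(g)-\chi^\tau(g)|^2\leq4\sum|\chi(g)|^2.
\]
So, under the probability measure $|\chi(g)|^2/|\Gamma|$, each irrational prime divides the order of $g$ with probability at least $\frac12$. Some element order is then divisible by half of these primes. By the claim, only $O(\log n)$ primes are irrational or divide $n$. By Theorem~\ref{th:crude}, they contribute $O(n(\log\log n)^2)$ to $\log|\oG|$.

\emph{Rational primes.} Let $P$ be a Sylow subgroup for a rational prime $p$, so that $\chi|_P$ is rational-valued. Schur's bound for such groups (see~\cite[Lecture~I]{Ser07}) reads $\log_p|P|\leq\sum_{i\geq0}\lfloor n/(p^i(p-1))\rfloor$. Thus the primes $p>n+1$ contribute nothing, and the primes $p\leq\sqrt n+1$ contribute at most $\frac12n\log n+O(n)$.

For the remaining primes we have $p(p-1)>n$. The Galois conjugates of a nonlinear constituent of $\chi|_P$, or of a linear one of order greater than $p$, would have total degree at least $p(p-1)$. So $P$ is elementary abelian, say of rank $k\geq1$. Some $g\in P\setminus\{1\}$ lies in the kernel of $k-1$ independent weights and of all their Galois conjugates. This gives $(k-1)(p-1)\leq\frac{63}{64}n$. These primes therefore contribute at most $\frac{63}{128}n\log n+O(n)$.
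\end{proof}

Below, and again in Section~\ref{se:final}, we use the inequality
\begin{equation}\label{eq:fact}
(a+1)!\,(b+1)!\leq(a+b+1)!.
\end{equation}

\begin{theorem}\label{th:prim}
If $n$ is large and $\Gamma\leq\GL_n(\CC)$ is finite and primitive, then $|\oG|\leq(n+1)!$.
\end{theorem}

\begin{proof}
Suppose first that $\Gamma$ preserves no nontrivial decomposition $\CC^n=V_1\otimes V_2$ factor by factor. By Clifford theory, a minimal normal subgroup $M$ of $\oG$ is then irreducible. So its centralizer in $\PGL_n(\CC)$ embeds in $\mathrm{Hom}(M,\CC^*)$. If $M$ is abelian, then $|M|=n^2$ and $|\oG|\leq n^{O(\log n)}$.

Otherwise $M=S^k$ and $n=m^k$, with $S\leq\PGL_m(\CC)$ simple and irreducible. We have $|\oG|\leq k!|A|^k$, where $A$ is the normalizer of $S$ in $\PGL_m(\CC)$. The group $A$ is almost simple. It is either primitive or acts faithfully on at most $m$ blocks, so $\log|A|=O(m\log^2m)$. This settles the case $k\geq2$.

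Let $k=1$. By Proposition~\ref{pr:large}, we may assume that $\nu(g)\leq n/64$ for some $g\in\oG\setminus\{1\}$. A suitable commutator of $g$ with an element of $S$ is a nontrivial element of $S$ of support at most $n/32$. By Theorem~\ref{th:alt}, $S\simeq\mathrm{Alt}(l)$ for some large $l$. Schur showed that this group has no nontrivial projective representation of degree less than $l-1$. Hence $|\oG|\leq l!\leq(n+1)!$.

In the remaining case, $\oG$ embeds in a product of at least two primitive groups of the kind just considered, of degrees $n_i\geq2$ with $\prod n_i=n$. Each has order $O((n_i+1)!)$, and $\sum n_i\leq n/2+2$. By \eqref{eq:fact}, $|\oG|\leq n^{O(1)}\lfloor n/2+3\rfloor!$.
\end{proof}

Theorems~\ref{th:crude} and~\ref{th:prim} hold over any algebraically closed field whose characteristic does not divide $|\Gamma|$, by lifting the representation to characteristic zero.

\section{Dimensional estimates}\label{se:dimest}

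From now on $K$ is algebraically closed of characteristic $p\geq0$. A \emph{simple algebraic group} is connected, almost simple and without central elements other than $1$. Such a group is simple as an abstract group.

\subsection{Closures of finite degree}

We view $\PGL_n$ as an open subset of $\mathbb P(\mathrm{Mat}_n)$. The degree of a subvariety is the sum of the degrees of the closures of its components. If $Z$ is cut out in $Y$ by any number of forms of degree $t$, then B\'ezout's theorem shows, as in~\cite[\S 2.3]{BD24}, that its components $Z_i$ satisfy
\begin{equation}\label{eq:bezout}
\sum_i\deg(Z_i)t^{\dim Z_i}\leq\deg(Y)t^{\dim Y}.
\end{equation}
The closure of the image of $Y$ under a map given by forms of degree $t$ also has degree at most $\deg(Y)t^{\dim Y}$. By Noether normalization, the forms of degree $t$ restricted to an irreducible variety of dimension $d\geq1$ span a space of dimension at least
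\begin{equation}\label{eq:hilbert}
\binom{t+d}{d}\geq\left(1+\frac td\right)^d.
\end{equation}

For $\Gamma\leq\PGL_n$, let $\Gamma^{[t]}$ be the common zero set in $\PGL_n$ of the forms of degree $t$ vanishing on $\Gamma$. This is the finite degree closure of Nie and Wang~\cite{NW15}. It is a closed subgroup, since $g\in\Gamma^{[t]}$ if and only if $g^{\otimes t}$ lies in the algebra spanned by the $\gamma^{\otimes t}$. We say that $\Gamma$ is \emph{$t$-dense} in $G$ if $\Gamma\leq G\leq\Gamma^{[t]}$. This implies $t'$-density for all $t'\leq t$.

If $p>nt$ and $u\in\Gamma$ is unipotent, then
\begin{equation}\label{eq:curve}
\sum_{i<n}\binom zi(u-1)^i\in\Gamma^{[t]}\qquad\text{for all }z\in K.
\end{equation}
Indeed, a polynomial in $z$ of degree less than $p$ that vanishes on $\FF_p$ is zero.

\begin{lemma}\label{le:envelope}
Let $\Gamma\leq G\leq\PGL_n$, with $\Gamma$ finite and $G$ closed, and let $t\geq1$. There is a connected closed $H\leq G$, normalized by $\Gamma$, such that $\Gamma\cap H$ is $t$-dense in $H$ and
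\[
[\Gamma:\Gamma\cap H]\deg(H)\leq\deg(G)\,t^{\dim G-\dim H}.
\]
If $G=\PGL_n$ and $p>nt$, we may take $H$ to contain all $p$-elements of $\Gamma$.
\end{lemma}

\begin{proof}
Start with $H=G^{\mathrm o}$. As long as $\Gamma\cap H$ is not $t$-dense in $H$, replace $H$ by the smaller group $(H\cap(\Gamma\cap H)^{[t]})^{\mathrm o}$. All components of an algebraic group have the same degree, so \eqref{eq:bezout} shows that the inequality is preserved. The curves in \eqref{eq:curve} remain in $H$ at every step.
\end{proof}

\begin{lemma}\label{le:normal}
Let $G\leq\PGL_n$ be a simple algebraic group, and let $\Gamma\leq G$.
\begin{enumerate}[(a)]
\item If $\Gamma$ is $nt$-dense, every nontrivial subgroup of $G$ normalized by $\Gamma$ is $t$-dense.
\item If $\Gamma$ is $2$-dense, then $C_G(\Gamma)=1$.
\item If $\Gamma$ is finite and $t$-dense with $t\geq2n^2$, then its socle $S$ is non-abelian simple and $\lfloor t/n^2\rfloor$-dense, and $|S|\geq(t/n^4)^{\dim G}$.
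\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $M$ be the subgroup, let $x\in M^{[t]}$, and let $f$ be a form of degree $t$ vanishing on $M$. The form $g\mapsto f(gx\,\mathrm{adj}(g))$ has degree $nt$ and vanishes on $\Gamma$, hence on $G$. So $G\cap M^{[t]}$ is normal in $G$, and equals $G$.

(b) Commuting with a given element of $\PGL_n$ is a quadratic condition.

(c) Apply (a) to a minimal normal subgroup of $\Gamma$, and then to one of its simple factors $S$. By (b), $S$ is non-abelian and is the whole socle. The bound on $|S|$ follows from \eqref{eq:hilbert}.
\end{proof}

\begin{lemma}\label{le:quot}
Let $H\leq\PGL(V)$ be closed and connected, with preimage $\tilde H\leq\GL(V)$. There are morphisms $\pi_i$ from $H$ onto simple algebraic groups $H_i\leq\PGL(U_i)$, one for each simple factor of $\tilde H/R_u(\tilde H)$, such that
\begin{enumerate}[(a)]
\item their common kernel in $\tilde H$ is the preimage of $Z(\tilde H/R_u(\tilde H))$;
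\item each $U_i$ is a tensor factor of a composition factor of the $\tilde H$-module $V$;
\item $\pi_i$ maps $t$-dense subgroups of $H$ to $t$-dense subgroups of $H_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $i$-th simple factor acts nontrivially on some composition factor of $V$. Write the latter as $U_i\otimes U_i'$, where the $i$-th factor acts irreducibly on $U_i$ and trivially on $U_i'$. Each $g\in\tilde H$ acts as some $g_i\otimes g_i'$, and we let $\pi_i(g)$ be the class of $g_i$. This gives (a) and (b).

For a linear functional $\phi$, the entries of $\phi(g_i')g_i$ are linear in $g$. So, if $f$ is a form of degree $t$, then $\phi(g_i')^tf(g_i)$ is a form of degree $t$ in $g$. This gives (c).
\end{proof}

\subsection{The estimate}

The next result is a version of~\cite[Thm.~4.2]{LP11} for simple groups. In~\cite[Thm.~5.3]{BD24}, which builds on~\cite{BDH24}, the corresponding constant is $(2d\deg Y)^{d^{\dim Y}}$. Our argument is close in spirit to the zero estimates of transcendence theory~\cite{Phi86}.

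\begin{theorem}\label{th:dimest}
Let $G\leq\PGL_n$ be closed and connected, of dimension $d\geq1$. Let $S\leq G$ be a finite simple group contained in no proper connected closed subgroup, and put $Q=|S|^{1/d}$. If $S$ is not $t$-dense in $G$, then
\[
|S\cap Y|\leq\deg(Y)\,t^{\dim Y}\qquad\text{for every subvariety }Y\subseteq G.
\]
Moreover, $S$ is not $\lfloor dQ\rfloor$-dense. In particular $|S\cap Y|\leq\deg(Y)(dQ)^{\dim Y}$.
\end{theorem}

\begin{proof}
The group $Z=G\cap S^{[t]}$ is proper in $G$, so the normal subgroup $S\cap Z^{\mathrm o}$ of $S$ is trivial. Distinct points of $S\cap Y$ therefore lie in distinct components of $Z\cap Y$, and \eqref{eq:bezout} applies. For $t=\lfloor dQ\rfloor$, the dimension in \eqref{eq:hilbert} exceeds $|S|$, so some form of degree $t$ vanishes on $S$ and not on $G$.
\end{proof}

\section{Finding a simple group of Lie type}\label{se:lie}

Let $A\geq10$ be a large absolute integer. Put $t_1=1$, and for $n\geq2$ put
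\[
t_n=\begin{cases}n^A&\text{if }p>n^{3A},\\ n^At_{\lfloor9n/10\rfloor}&\text{otherwise.}\end{cases}
\]
This sequence is increasing, and $t_n\leq n^{O(\log n)}$. Our goal is the following.

\begin{theorem}\label{th:lie}
Let $G\leq\PGL_n$ be a simple algebraic group, and let $\Gamma$ be a finite $t_n$-dense subgroup. Then $p>0$, and the socle of $\Gamma$ is a simple group of Lie type $[G_1^F,G_1^F]$, where $G_1$ is a simple algebraic group over $K$ with $\dim G_1\leq\dim G$ and $\rk G_1\geq\rk G-14$.
\end{theorem}

We use the following known results, none of which depends on CFSG.
\begin{enumerate}[(F1)]
\item For every $r$ there is an effective $c(r)$ as follows. Let $G$ be adjoint simple of rank at most $r$, in its adjoint embedding. If a finite $\Gamma\leq G$ lies in no proper closed subgroup of degree at most $c(r)$, then $p>0$ and $[G^F,G^F]\leq\Gamma\leq G^F$ for a Steinberg endomorphism $F$, with $[G^F,G^F]$ simple. See~\cite[Thm.~0.5]{LP11} and~\cite[Thm.~6.7]{BD24}.
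\item For an almost simple algebraic group of large rank $\rho$, every nontrivial irreducible module of dimension at most $\rho^2/4$ is a twist of the natural irreducible module or of its dual. The same holds for $\SL_{\rho+1}(q)$ in its defining characteristic. See~\cite[Prop.~5.4.11]{KL90} and~\cite[Thm.~5.1]{Lub01}.
\item A finite simple group of Lie type has solvable outer automorphism group~\cite{Ste68}. Consequently, let $\Delta$ be a subdirect product of almost simple groups with socles $\Sigma_i$ of Lie type. Then $\Delta\cap\prod\Sigma_i$ projects onto each $\Sigma_i$. So it is a direct product of simple groups including a copy of each $\Sigma_i$, and it is the last term of the derived series of $\Delta$.
\end{enumerate}

\subsection{Reduction to classical groups}

We prove Theorem~\ref{th:lie} by induction on $n$. Let $S$ be the socle of $\Gamma$, and let $H\leq G$ be a minimal connected closed subgroup containing $S$. By Lemma~\ref{le:normal}, $S$ is simple, and every nontrivial normal subgroup of $H$ has trivial centralizer. So $H$ is a simple algebraic group.

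We claim that $\rk H\geq\rk G-14$. We may assume that $r=\rk G\geq15$, so that $G$ is classical. As $S$ is $n$-dense, $\Lie H$ is a nontrivial $G$-module. Hence $\dim H\geq15$ and $\rk H\geq3$. Choose maximal tori $T_H\leq T$ of $H$ and $G$. Then $\Lie T_H=\Lie H\cap\Lie T$ is invariant under the subgroup $\mathrm{Alt}(r)$ of the Weyl group. As a module for this subgroup, $\Lie T$ has the composition factors of the permutation module: one of dimension at least $r-2$, and at most two trivial ones. So $\rk H\geq r-2$, proving the claim.

Let $r_0$ be a large absolute constant, chosen before $A$. A proper closed subgroup of $H$ containing $S$ has at least $|S|\geq2^{A-4}$ components. So, if $\rk H\leq r_0$, the theorem follows from (F1) for the adjoint group of $H$.

Otherwise we replace $G$ by $H$ and change its embedding. Bijective isogenies preserve the minimality of $H$, and for $p=2$ they take type $C$ to type $B$. We arrive at the following situation.

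\begin{assumption}
$\tilde G$ is one of $\SL(V)$, $\mathrm{Sp}(V)$ with $p\neq2$, or the connected group $\mathrm{SO}(V)$. The dimension $N=\dim V\leq n+1$ is large, and $G$ is the image of $\tilde G$ in $\PGL(V)$. The finite simple group $S\leq G$ lies in no proper connected closed subgroup. With $d=\dim G$, we have $Q=|S|^{1/d}\geq t_n/n^4$.
\end{assumption}

The group $G$ is the identity component of a group defined by quadrics, so $\deg G\leq2^{N^2}\leq8^d$. By Theorem~\ref{th:dimest} with $Y=G$, the group $S$ is $t$-dense for all $t<Q/8$. In particular it is $N^3$-dense.

Let $\alpha$ be the highest root. The irreducible module $L(\alpha)$ is a subquotient of $\mathrm{End}(V)$, so $S$ is irreducible on it by density. This module is nontrivial and self-dual. A group of odd order has no such irreducible module, by Brauer's permutation lemma. Hence $|S|$ is even.

Put $\tau=t_{\lfloor9n/10\rfloor}$. We claim that
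\begin{equation}\label{eq:Q}
Q\geq n^{A-4}\tau.
\end{equation}
This is immediate unless $p>n^{3A}$. In that case $p$ divides $|S|$. Indeed, $S$ is primitive or embeds in $\mathrm{Sym}(N)$, so otherwise Theorem~\ref{th:crude} would give $|S|\leq e^{O(N\log^2N)}<2^d$. For $t=\lfloor dQ\rfloor$, the group $(S^{[t]})^{\mathrm o}$ is a proper subgroup of $G$, so it meets $S$ trivially. By \eqref{eq:curve} we must have $p\leq Nt\leq N^3Q$. This gives \eqref{eq:Q}, as $\tau\leq n^A$.

\subsection{Finding an element of bounded support}

Let $\tilde S$ be the preimage of $S$ in $\tilde G$.

\begin{lemma}\label{le:y}
There is $y\in S$ with $\nu(y)\geq N/8$ such that $C_G(y)$ contains an algebraic subgroup $L$ of type $A_\ell$ with $\ell\geq N/7$.
\end{lemma}

\begin{proof}
The centralizer of any involution $x\in S$ contains such an $L$. For $p\neq2$, it contains the classical groups of both eigenspaces of a lift of $x$, or $\SL_{N/2}$ if these are totally singular. For $p=2$ and $\tilde G=\SL(V)$, it contains $\SL_a$ and $\SL_b$, where $a$ and $b$ count the Jordan blocks of sizes $1$ and $2$. For $p=2$ in the presence of a form, the space is the orthogonal sum of an $x$-invariant subspace of bounded dimension and of $V'\oplus V'^*$, with $V'$ and $V'^*$ totally singular and $x$-invariant~\cite[\S\S 7--8]{AS76}. (For odd $N$, apply this to the isogenous symplectic group.) We then argue on $V'$ as in the linear case.

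So we are done if $\nu(x)\geq N/8$. Otherwise, note that by density some element of $S$ has $N$ distinct eigenvalues. Write it as a product of conjugates of $x$. Some partial product $y$ has $N/8\leq\nu(y)\leq N/4$. A lift of $y$ is scalar on a direct summand of $V$ of dimension at least $N/2-1$, which we can take to be nondegenerate if there is a form. The classical group of this summand contains a suitable $L$.
\end{proof}

\begin{proposition}\label{pr:support}
We have $p>0$, and $\tilde S$ contains a semisimple element $h$ of order at least $N-1$ with $\rk(h-1)\leq70$.
\end{proposition}

\begin{proof}
Take $y,L$ as in Lemma~\ref{le:y}, and put $Z=C_G(y)$. Both $Z$ and the conjugacy class of $y$ in $G$ have degree $N^{O(d)}$. Theorem~\ref{th:dimest} bounds the size of the class of $y$ in $S$, and gives
\[
|S\cap Z|\geq N^{-O(d)}Q^{\dim Z}.
\]
Apply Lemma~\ref{le:envelope} to $S\cap Z\leq Z$ with $t=\tau$. We obtain a connected $H\leq Z$, of codimension $\kappa$ say, in which $S\cap H$ is $\tau$-dense. Using Theorem~\ref{th:dimest} with $Y=H$, we get
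\[
|S\cap Z|\leq N^{O(d)}\tau^\kappa Q^{\dim Z-\kappa}.
\]
Thus $(Q/\tau)^\kappa\leq N^{O(d)}$, with a constant independent of $A$. By \eqref{eq:Q}, $\kappa\leq N^2/1000$ if $A$ is large.

The group $(H\cap L)^{\mathrm o}$ has codimension at most $\kappa$ in $L$. Comparing Borel subgroups, we see that its reductive quotient has at least $\ell^2/2-\kappa\geq0.45\ell^2$ positive roots. It has rank at most $\ell$, and a simple factor of rank $\rho$ has at most $\rho\max\{\rho,15\}$ positive roots. So some simple factor has rank at least $0.45\ell\geq N/16$. Hence one of the groups $H_i$ of Lemma~\ref{le:quot}, say $H_1$, has rank at least $N/16$.

Being connected, $\tilde H$ commutes with a lift of $y$. Each of its composition factors on $V$ is thus isomorphic to a subquotient of an eigenspace of that lift. So $\dim U_i\leq7N/8\leq9n/10$, and the induction hypothesis applies to every $\pi_i(S\cap H)$. Hence $p>0$, and all the socles $\Sigma_i$ are of Lie type. Moreover, $\Sigma_1$ comes from an algebraic group of rank at least $N/17$ over some $\FF_q$. Lemma~\ref{le:normal}(c) gives $q\geq\tau/n^4\geq N$. Such a classical group contains a nontrivial quotient of $\SL_m(q)$ with $m\geq N/35$.

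Let $V^{\mathrm{ss}}$ be the sum of the composition factors of $\tilde H$ on $V$. The image of $\tilde S\cap\tilde H$ in $\GL(V^{\mathrm{ss}})$ is a central extension of its image in $\prod H_i$. By (F3), the latter contains a copy of $\Sigma_1$. So the former contains a perfect central extension of $\mathrm{PSL}_m(q)$, which is a quotient of $\SL_m(q)$.

By (F2), $\SL_m(q)$ has at most $35$ nontrivial composition factors on $V^{\mathrm{ss}}$, all twists of the natural module or its dual. Let $\zeta$ generate $\FF_q^*$. We take for $h$ a $p'$-element of $\tilde S\cap\tilde H$ that acts on $V^{\mathrm{ss}}$ as $\mathrm{diag}(\zeta,\zeta^{-1},1,\ldots,1)\in\SL_m(q)$ does.
\end{proof}

\subsection{Finding the finite field}

A bounded number of conjugates of $h$ generate a group of bounded dimension, to which we can apply (F1).

\begin{proposition}\label{pr:root}
There is a long root subgroup $U$ of $G$ with $|S\cap U|\geq4$.
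\end{proposition}

\begin{proof}
Fix a large absolute constant $k$, and then a constant $t_0$ that is large in terms of $k$. Both are chosen before $r_0$. Put $B=t_0^{70}$. As long as $h$ has an eigenvalue $\neq1$ of order at most $B$, raise $h$ to that order. After at most $70$ steps, all eigenvalues $\neq1$ have order greater than $B$. We still have $h\neq1$, since $N-1>B^{70}$. Let $E=(h-1)V$, and let $e$ be the $h$-equivariant projection onto $E$.

\emph{Choosing conjugates.} For $\gamma_1,\ldots,\gamma_k\in\tilde G$, put $b_{ij}=e\gamma_i^{-1}\gamma_j|_E$. Consider the following conditions:
\begin{enumerate}[(i)]
\item each $b_{ij}$, and the block matrix $(b_{ij})$, is invertible;
\item $b_{12}b_{23}b_{31}$ and $b_{12}b_{24}b_{41}$ generate the algebra $\mathrm{End}(E)$;
\item if $\tilde G=\SL(V)$, then $\tr(b_{12}b_{23}b_{31})\neq\tr(b_{13}b_{32}b_{21})$.
\end{enumerate}
For $\SL(V)$, the $b_{ij}$ with $i\neq j$ can be given generic values. In the other cases $b_{ji}$ is the adjoint of $b_{ij}$, and by Witt's theorem the $b_{ij}$ with $i<j$ can be given generic values. So (i)--(iii) hold outside the zeros of a multihomogeneous polynomial that is nonzero on $\tilde G^k$ and has degree $O(N)$ in each $\gamma_i$. Using density in one variable at a time, we can satisfy them with all $\gamma_i\in\tilde S$.

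Put $h_i=\gamma_ih\gamma_i^{-1}$, $e_i=\gamma_ie\gamma_i^{-1}$ and $W=\sum\gamma_iE$. By (i), this sum is direct and $V=W\oplus\bigcap\ker e_i$. So $\Delta=\langle h_1,\ldots,h_k\rangle$ is a subgroup of the classical group of $W$ of the same kind as $\tilde G$. Let $G_W$ be the image of this classical group in $\PGL(W)$. We claim that $\overline\Delta$ is $t_0$-dense in $G_W$.

\emph{Proof of density.} The closure of degree $t_0$ of $\langle h_i\rangle$ in $\PGL(W)$ consists of polynomials in $h_i$. By \eqref{eq:bezout}, it has at most $B$ components. Lift its identity component to a torus $T_i\leq\GL(W)$ acting trivially on $W\cap\ker e_i$. Then $T_i$ contains some $h_i^j$ with $1\leq j\leq B$, and $e_i$ is a polynomial in $h_i^j$. By (i) and (ii), the connected group $M=\langle T_1,\ldots,T_k\rangle$ is irreducible on $W$. Its image lies in $(\overline\Delta^{[t_0]})^{\mathrm o}\leq G_W$.

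Suppose that $M$ preserves $W=W_1\otimes W_2$ with $2\leq\dim W_1\leq\dim W_2$. A semisimple element that is not scalar on $W_1$ has support at least $\dim W_2\geq\sqrt k>70$. So all the $T_i$ are scalar on $W_1$, contradicting irreducibility. Hence $M'=[M,M]$ is almost simple, say of rank $\rho$.

Subtracting from a nontrivial cocharacter of $T_1$ its image under a suitable reflection, we get a nonzero multiple of a coroot. So this coroot acts nontrivially on a space of dimension at most $140$. Its Weyl conjugates span the rational coroot space, so the nonzero weight spaces of $M'$ have total dimension at most $140\rho$. The zero weight space is no larger, being spanned by images of the weight spaces of positive multiples of simple roots. Thus $k\leq\dim W\leq280\rho$. By (F2), $M'$ is $\SL(W)$, $\mathrm{Sp}(W)$ or $\mathrm{SO}(W)$.

If $\tilde G$ is symplectic or orthogonal, the image of $M'$ must now be $G_W$; recall that $p\neq2$ in the symplectic case. Suppose that $\tilde G=\SL(V)$ and $M'$ preserves a nondegenerate bilinear form. The $T_i$ then consist of similitudes with large fixed spaces, hence of isometries. So the $e_i$ are self-adjoint and $\tr(e_1e_2e_3)=\tr(e_3e_2e_1)$, contradicting (iii). This proves the claim.

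As $t_0$ is large and $\dim W\leq70k$, (F1) applies to $\overline\Delta\leq G_W$. So $\overline\Delta$ contains $[G_W^F,G_W^F]$, over a field with at least $4$ elements. The long root subgroups of the classical group of $W$ are long root subgroups of $\tilde G$, and the result follows.
\end{proof}

\subsection{Finding the simple group}

The construction of $F$ below adapts the one in~\cite[\S\S 9, 11]{LP11}.

\begin{proof}[End of the proof of Theorem~\ref{th:lie}]
Let $U=U_\alpha$ be as in Proposition~\ref{pr:root}, and put $q=|S\cap U|$. Let $P=N_G(U)$ and $R=R_u(P)$. Let $\mathcal U$ be the set of $S$-conjugates of $U$.

Two opposite members of $\mathcal U$ generate a copy of $\SL_2(K)$. Their intersections with $S$ are two Sylow $p$-subgroups, of order $q\geq4$, of the finite group they generate. By Dickson's classification of the finite subgroups of $\SL_2(K)$~\cite[Ch.~3, \S 6]{Suz82}, this group is a conjugate of $\SL_2(q)$. In standard coordinates, the two intersections are therefore
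\begin{equation}\label{eq:dickson}
x_\alpha(c\FF_q)\quad\text{and}\quad x_{-\alpha}(c^{-1}\FF_q)\qquad\text{for some }c\in K^*.
\end{equation}

\emph{The endomorphism $F$.} Let $v$ be a highest weight vector of $L(\alpha)$. The group $P$ acts on $U$ and on $Kv$ by the same character. So $\iota(gx_\alpha(a)g^{-1})=a\,gv$ defines a $G$-equivariant map on long root elements.

Normalize the invariant bilinear form on $L(\alpha)$ so that $(\iota x_\alpha(a),\iota x_{-\alpha}(b))=ab$. The form vanishes on pairs coming from non-opposite root subgroups, by weight considerations. By \eqref{eq:dickson}, it takes values in $\FF_q$ on the $\FF_q$-span $L_0$ of the sets $\iota(S\cap U')$, $U'\in\mathcal U$. The space $L_0$ is $S$-invariant, so it spans $L(\alpha)$ over $K$. As the form is nondegenerate, $L_0$ is an $\FF_q$-structure on $L(\alpha)$. It also follows that some member of $\mathcal U$ is opposite to $U$, and we choose the maximal torus so that this member is $U_{-\alpha}$.

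Let $G_1$ be the bijective image of $G$ in $\GL(L(\alpha))$, so that $\deg G_1\leq(8N)^d$. Let $F$ be the Frobenius map of $\GL(L(\alpha))$ defined by $L_0$. The group $G_1\cap F(G_1)$ contains $S$ and has at most $(8N)^{2d}<|S|$ components. So its identity component contains $S$. By minimality $F(G_1)=G_1$, and $S\leq G_1^F$.

\emph{The unipotent radical.} We claim that $|S\cap R|\geq q^{\dim R}$. Every $U'\in\mathcal U$ opposite to $U$ equals $uU_{-\alpha}u^{-1}$ for a unique $u\in R$. Take $\zeta\in\FF_q^*$ with $\zeta^2\neq1$, and put $s=\alpha^\vee(\zeta)$. By \eqref{eq:dickson}, both $s$ and $usu^{-1}$ lie in $S$. Since $C_R(s)=1$, the map $w\mapsto wsw^{-1}s^{-1}$ is injective on $R$, so it permutes the finite set $S\cap R$. It sends $u$ into this set. Therefore $u\in S$.

The vector group $R/U$ has coordinates $u_\delta$, indexed by the roots $\delta$ with $\langle\delta,\alpha^\vee\rangle=1$. In a Chevalley basis,
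\[
\mathrm{Ad}(u)e_{-\alpha}=e_{-\alpha}+\sum_\delta\pm u_\delta e_{\delta-\alpha}+(\text{terms of nonnegative $\alpha^\vee$-weight}).
\]
Suppose that a nontrivial relation $\sum c_\delta u_\delta=0$ holds on $S\cap R$. Let $f_1(g)$ be the coefficient of $e_{-\alpha}$ in $\mathrm{Ad}(g)e_\alpha$. Let $f_2(g)$ be the combination, with weights $\pm c_\delta$, of the coefficients of the $e_{\delta-\alpha}$. If $g\in S$ and $f_1(g)\neq0$, then $gUg^{-1}$ is opposite to $U$, and so $f_2(g)=0$. Thus $f_1f_2$ vanishes on $S$ but not on $G$, contradicting $2N$-density.

So the image of $S\cap R$ spans $R/U$ over $K$. It is an $\FF_q$-subspace, because $\alpha^\vee(\FF_q^*)\leq S$ acts on $R/U$ by scalars. Together with $|S\cap U|=q$, this proves the claim.

The image of $P$ in $G_1$ is the stabilizer of an $\FF_q$-rational line. So its unipotent radical is $F$-stable, and has exactly $q^{\dim R}$ fixed points. By the claim, all of them lie in $S$. The same holds for the opposite parabolic subgroup. These two finite groups generate $O^{p'}(G_1^F)=[G_1^F,G_1^F]$ by~\cite[Prop.~6.2]{BT73}. As $S$ is simple, it equals this normal subgroup of $G_1^F$.
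\end{proof}

\section{Proof of the main theorem}\label{se:final}

We need one standard estimate for outer automorphisms.

\begin{lemma}\label{le:out}
Let $\Sigma\leq\PGL_m(K)$ be an irreducible finite simple group of Lie type in characteristic $p$. Then $\Sigma$ has index $m^{O(1)}$ in its normalizer.
\end{lemma}

\begin{proof}
The centralizer is trivial, so the index is the order of the stabilizer of the representation in $\mathrm{Out}(\Sigma)$. Diagonal and graph automorphisms contribute a factor $O(m)$. By Steinberg's tensor product theorem~\cite[\S 13]{Ste68}, the representation is uniquely a product of Frobenius twists of restricted ones, of which between $1$ and $\log_2m$ are nontrivial. Field automorphisms shift the twists cyclically, so they contribute a factor $O(\log m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We may assume that $K$ is algebraically closed and $n\geq2$.

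\emph{The general bound.} Apply Lemma~\ref{le:envelope} to $\oG\leq\PGL_n$ with $t=t_n$. Let $\tilde H\leq\GL_n$ be the preimage of the resulting group. Then $\Gamma_0=\Gamma\cap\tilde H$ is normal in $\Gamma$, of index at most $t_n^{n^2}=e^{O(n^2\log^2n)}$.

Take the maps $\pi_i$ of Lemma~\ref{le:quot}, of which there are at most $n$. By Theorem~\ref{th:lie}, each $\pi_i(\Gamma_0)$ is almost simple, with socle $\Sigma_i$ of Lie type in characteristic $p$. By density, $\Sigma_i$ is irreducible on $U_i$. Define
\[
\Gamma_1=\Gamma_0\cap\bigcap_i\pi_i^{-1}(\Sigma_i),\qquad\Gamma_2=\Gamma_0\cap\bigcap_i\ker\pi_i,\qquad\Gamma_3=\Gamma\cap R_u(\tilde H).
\]
The groups $\Gamma_2$ and $\Gamma_3$ are normal in $\Gamma$. Since $\Gamma_2/\Gamma_3$ is central in a connected reductive group and $\Gamma_3$ is unipotent, \eqref{main-c} and \eqref{main-d} hold. By (F3), $\Gamma_1$ is normal in $\Gamma$ and \eqref{main-b} holds. Lemma~\ref{le:out} gives $[\Gamma_0:\Gamma_1]\leq n^{O(n)}$, proving \eqref{main-a}.

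If $p>n^C$ with $C$ large, then $\Gamma_0$ contains all $p$-elements of $\Gamma$, and each $[\pi_i(\Gamma_0):\Sigma_i]$ is less than $p$. So in this case
\begin{equation}\label{eq:coprime}
p\nmid|\Gamma/\Gamma_1|.
\end{equation}

\emph{The sharp bound for primitive groups.} Let $X\leq\GL_m(K)$ be finite and primitive, with $p=0$, $p\nmid|X|$ or $p>m^C$. We claim that there is $X_1\unlhd X$, containing $Z(X)$, such that $X_1/Z(X)$ is as in \eqref{main-b} and $[X:X_1]\leq f(m)$. Here $f$ is a fixed function with $f(1)=1$ and $f(m)=(m+1)!$ for large $m$.

In the first two cases we take $X_1=Z(X)$, and use Theorems~\ref{th:crude} and~\ref{th:prim}. In the third, take $X_1,X_2,X_3$ as constructed above. By primitivity, $X_3=1$ and $X_2=Z(X)$. If $X_1=X_2$, then $p\nmid|X|$ by \eqref{eq:coprime}, and we are done.

Otherwise $X$ preserves a decomposition $K^m=V_1\otimes V_2$, where $\dim V_1\geq2$ and $X_1$ is irreducible on $V_1$ and scalar on $V_2$. The image of $X$ in $\PGL(V_2)$ is primitive, and has order prime to $p$ by \eqref{eq:coprime}. So its order is $O(\lfloor m/2+1\rfloor!)$. The space $V_1$ is a tensor product of irreducible projective representations of the simple factors of $X_1/Z(X)$, which number at most $\log_2m$. By Lemma~\ref{le:out}, $X_1/Z(X)$ has index $m^{O(\log m)}$ in its normalizer in $\PGL(V_1)$. Hence $[X:X_1]\leq m^{O(\log m)}\lfloor m/2+1\rfloor!$, which proves the claim.

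\emph{The sharp bound in general.} Write the $j$-th composition factor of the $\Gamma$-module $K^n$ as a sum of $k_j$ blocks of dimension $m_j$, permuted transitively by $\Gamma$, such that the stabilizer of a block induces a primitive group $X$ on it. Choose $X_1$ for one block in each orbit, and transport it to the others by conjugation.

We now redefine the three subgroups. Let $\Gamma_1$ consist of the elements that preserve every block and act on it by an element of its group $X_1$. Let $\Gamma_2$ consist of those that act by a scalar on every block, and $\Gamma_3$ of those that act trivially on every block. These subgroups are normal, and \eqref{main-c} and \eqref{main-d} hold. The image of $\Gamma_1$ in each $X_1/Z(X)$ is normal. So $\Gamma_1/\Gamma_2$ is a subdirect product of simple groups of Lie type, which gives \eqref{main-b}. Finally,
\[
|\Gamma/\Gamma_1|\leq\prod_jk_j!\,f(m_j)^{k_j},\qquad\sum_jk_jm_j=n.
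\]

We have $k!f(m)^k\leq(km+1)!$ whenever $km$ exceeds an absolute constant. This is clear for $m=1$. For bounded $m\geq2$, the left-hand side is at most $k!e^{O(k)}$. For large $m$ it follows by induction on $k$, since $(km+1)!/((k-1)m+1)!\geq k(m+1)!$.

Let $u$ be the total dimension of the composition factors whose dimension does not exceed this constant. By \eqref{eq:fact}, $|\Gamma/\Gamma_1|\leq c^u(n-u+1)!$ for an absolute constant $c$. For $n\geq n_0$ we have
\[
\frac{(n+1)!}{(n-u+1)!}\geq((n+1)!)^{u/n}\geq c^u,
\]
and \eqref{eq:sharp} follows.
\end{proof}

\end{document}
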